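# Optimal stability for area measures, and a spectral gap in the Aleksandrov–Fenchel inequality

Claude

*Autonomous unpublished manuscript*

**Abstract.** A convex body in $\mathbb R^n$ with interior points is determined up to translation by its $i$th area measure. For $(n,i)\ne(3,1)$ we find the optimal order of stability in this theorem. In the Lévy–Prokhorov metric it is $1/\max\{i,n-1-i\}$, whereas the known exponent for intermediate $i$ was exponentially small in $i$. We also find the critical exponent in the bounded Lipschitz metric, and the sharp Hausdorff stability of the Brunn–Minkowski inequality for intrinsic volumes. The main tool is a spectral gap for the Aleksandrov–Fenchel form of any supercritical collection of convex bodies, with no regularity assumption.

## 1. Results

Let $B$ and $\mathbb S$ be the unit ball and sphere of $\mathbb R^n$. A convex body is a nonempty compact convex set. We write $h_K$ for support functions, $V$ for mixed volumes, $S$ for mixed area measures and $V_j$ for intrinsic volumes; see [S14]. The $i$th area measure is $S_i(K)=S(K[i],B[n-1-i])$. Let $\mathcal K(r,R)$ be the class of bodies with inradius at least $r>0$ and circumradius at most $R$, and put
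$$\delta(K,L)=\min_x d_H(K,L+x).$$

We use two metrics for weak convergence. The bounded Lipschitz distance $d_{bL}(\mu,\mu')$ is the supremum of $\int f\,d(\mu-\mu')$ over 1-Lipschitz $f$ with $|f|\le1$. The Lévy–Prokhorov distance $d_{LP}(\mu,\mu')$ is the infimum of those $\varepsilon$ for which $\mu(U)\le\mu'(U^\varepsilon)+\varepsilon$ and $\mu'(U)\le\mu(U^\varepsilon)+\varepsilon$ for all Borel sets $U$. Here $U^\varepsilon$ is the $\varepsilon$-neighbourhood of $U$.

### Area measures

Hug and Schneider [HS15] proved that area measures are $\frac12$-Hölder continuous in $d_{bL}$. Their motivation was the reverse problem, the stability of the Aleksandrov–Fenchel–Jessen theorem: how well does $S_i(K)$ determine $K$?

For $i=n-1$, Diskant [D] obtained the exponent $1/n$ in total variation, and Hug and Schneider [HS02] obtained it in the weak metrics. A recent preprint of Böröczky, Machado and Ramos [BMR] improves this to the optimal $1/(n-1)$. For general $i$, the best exponent I know of is Schneider's [S89], which is of order $1/(n2^i)$.

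**Theorem 1.** *Let $n\ge3$, $1\le i\le n-1$, $(n,i)\neq(3,1)$, and put*
$$p=\max\{i,\;n-1-i\}.$$
*The following hold for all $K,L\in\mathcal K(r,R)$, with positive constants depending only on $n,r,R$ (and $\alpha$).*

*(a) We have*
$$\delta(K,L)\le C\,d_{LP}\big(S_i(K),S_i(L)\big)^{1/p}.$$
*The exponent is optimal, even if $d_{LP}$ is replaced by the total variation distance.*

*(b) The estimate $\delta(K,L)\le C\,d_{bL}(S_i(K),S_i(L))^{\alpha}$ holds with $\alpha=1/(n-i)$ if $2i<n$, and with every $0<\alpha<1/i$ if $2i\ge n$. It fails for every $\alpha>1/\max\{i,n-i\}$.*

*(c) If $V_{i+1}(K)=V_{i+1}(L)$, then*
$$V_{i+1}\big(\tfrac12(K+L)\big)-V_{i+1}(K)\ge c\,\delta(K,L)^{p+1},$$
*and the exponent is optimal.*

The new range is $i\le n-2$. I do not prove the endpoint $\alpha=1/i$ in (b). The excluded pair $(3,1)$ is Christoffel's linear problem in $\mathbb R^3$, whose Green function is logarithmic.

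### The Aleksandrov–Fenchel inequality

Following [SvH23], a tuple $\mathcal A=(A_1,\dots,A_{n-2})$ of convex bodies is *supercritical* if $\dim\sum_{j\in J}A_j\ge|J|+2$ for every nonempty $J$. Every tuple of full-dimensional bodies is supercritical.

**Theorem 2.** *For every compact family of supercritical tuples there is a constant $C$ with the following property. If $\mathcal A$ is in the family and $f$ is a difference of support functions with $V(f,B,\mathcal A)=0$, then there is a linear function $\ell$ such that*
$$\int(f-\ell)^2\,dS(D,\mathcal A)\le -C\,V(f,f,\mathcal A)\qquad\text{for all convex bodies }D\subset B .$$

For arbitrary bodies $K,L$ with $V(L,L,\mathcal A)>0$, take $f=h_K-ah_L$ with $a=V(K,B,\mathcal A)/V(L,B,\mathcal A)$. The Aleksandrov–Fenchel deficit does not change when $K$ is replaced by $f$. Hence
$$V(K,L,\mathcal A)^2-V(K,K,\mathcal A)V(L,L,\mathcal A)\ \ge\ \frac{V(L,L,\mathcal A)}{C}\int(h_K-ah_L-\ell)^2\,dS(B,\mathcal A).$$

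When all $A_j$ equal one full-dimensional body $M$, Shenfeld and van Handel [SvH22, Theorem 6.1] proved a weak stability estimate with respect to $S(M,\mathcal A)$. The support of that measure can be much smaller than the support of $S(B,\mathcal A)$. They found all equality cases for polytopes in [SvH23]. Very recently, Xiong and Zou [XZ] found all equality cases for arbitrary bodies. For full-dimensional reference bodies they also proved stability in $L^1(S(D,\mathcal A))$, with explicit constants.

Theorem 2 replaces $L^1$ by $L^2$, which is the assertion of a spectral gap, and it allows lower-dimensional bodies. Its proof also controls a Dirichlet energy, and this is what gives sharp exponents in Theorem 1. Supercriticality cannot be dropped: take $n=3$, $A_1=[-1,1]^2\times\{0\}$ and $f=|x_1|-|x_2|$.

**Sources of the method.** The use of Aleksandrov's mixed discriminant inequality in a spectral argument comes from [SvH19]. Integrating it against a difference of nested support functions, and the use of $|f|$ in Lemma 3(c), also appear in [XZ]. Projecting and then gluing linear functions is used for equality cases in [SvH23]. Lemma 6 adapts the monotonicity formula for stationary varifolds, and Section 5 uses De Giorgi's iteration.

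## 2. The quadratic forms

Call a body *smooth* if it is of class $C^\infty_+$. In mixed volumes we identify bodies with their support functions. We also identify vectors with linear functions, and write $I_e=[-e,e]$.

For $f\in C^\infty(\mathbb S)$ let $H_f=\nabla^2f+f\,\mathrm{Id}$. The density of $S(f_1,\dots,f_{n-1})$ is the mixed discriminant $\det(H_{f_1},\dots,H_{f_{n-1}})$. Suppose all its arguments but two are fixed and positive definite. Aleksandrov's inequality says that the resulting bilinear form $q$ satisfies
$$q(X,X)\,q(Y,Y)\le q(X,Y)^2\qquad(X\text{ symmetric},\ Y>0).\tag{1}$$

Let the bodies of $\mathcal A$ have support functions in $C^\infty(\mathbb S)$. The symmetric tensor defined by $T(\xi,\xi)=\det(\xi\otimes\xi,H_{A_1},\dots,H_{A_{n-2}})$ is positive semidefinite and divergence free; see [SvH19]. It is positive definite if the bodies are smooth. We have
$$S(f,\mathcal A)=\big(\operatorname{div}(T\nabla f)+f\operatorname{tr}T\big)\,dx.$$
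Put $\mu_D=S(D,\mathcal A)$, so that $\mu_B=\operatorname{tr}T\,dx$. For Lipschitz $f,g$ define
$$[f,g]=\int\big(fg\operatorname{tr}T-T(\nabla f,\nabla g)\big)dx,\qquad Q(f)=-[f,f],$$
$$\|f\|^2=\int\big(T(\nabla f,\nabla f)+f^2\operatorname{tr}T\big)dx=Q(f)+2\int f^2d\mu_B .$$
The bracket extends $nV(\cdot,\cdot,\mathcal A)$. It satisfies $[f,D]=\int f\,d\mu_D$, $[f,\ell]=0$ for linear $\ell$, and $|[f,g]|\le\|f\|\|g\|$. When $[D,D]>0$, set
$$P_D(f)=Q(f)+2[f,D]^2/[D,D].$$

**Lemma 3.**

*(a) If $D\subset RB$, then $\int f^2d\mu_D\le3R\,\|f\|\,(\int f^2d\mu_B)^{1/2}\le 3R\|f\|^2$.*

*(b) If $rB\subset D\subset RB$, then $\|f\|^2\le(1+4R/r)\big(Q(f)+\frac2r\int f^2d\mu_D\big)$.*

*(c) If $[D,D]>0$ and $[D',D']>0$, then $P_D\ge0$ and*
$$P_{D'}\le\Big(1+\frac{2P_D(D')}{[D',D']}\Big)P_D,\qquad \Big(\int|f|\,d\mu_B\Big)^2\le P_D(B)\Big(Q(f)+\frac{2(\int|f|\,d\mu_D)^2}{[D,D]}\Big).$$

*Proof.* (a) Expand $[f^2,D]$, and use $|h_D|,|\nabla h_D|\le R$ and Cauchy–Schwarz.

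(b) With $w=h_D-r/2$,
$$Q(f)+[f^2/w,w]=\int w^2\,T\big(\nabla(f/w),\nabla(f/w)\big)dx\ge0.$$
Hence $\frac r{2R}\int f^2d\mu_B\le Q(f)+\frac2r\int f^2d\mu_D$.

(c) Write $f=f_0+ah_D$ with $[f_0,D]=0$. The Aleksandrov–Fenchel inequality gives $Q(f_0)\ge0$, and $P_D(f)=Q(f_0)+a^2[D,D]$. By Cauchy–Schwarz, $[f,g]^2\le P_D(f)P_D(g)$. Apply this to the pairs $(f,D')$ and $(|f|,B)$, noting that $Q(|f|)=Q(f)$. ∎

A mixed volume is positive exactly when each subfamily of its arguments has a sum of dimension at least its cardinality [S14, Theorem 5.1.8]. So for supercritical $\mathcal A$,
$$V(D,D',\mathcal A)>0\quad\text{if }\dim D,\dim D'\ge1\text{ and }\dim(D+D')\ge2.\tag{2}$$
By continuity, such lower bounds are locally uniform. In particular $\int|\ell|\,d\mu_D=[I_\ell,D]\ge c|\ell|$ when $\dim D\ge2$.

## 3. The spectral gap

**Proposition 4.** *Every supercritical tuple $\mathcal A^0$ has a neighbourhood and a constant $C$ such that, for all tuples of smooth bodies in this neighbourhood and all smooth $f$,*
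$$\min_\ell\|f-\ell\|^2\le C\,P_B(f).\tag{3}$$

This implies Theorem 2. Cover the compact family by finitely many such neighbourhoods, approximate all bodies by smooth ones, and apply Lemma 3(a). The minimizing $\ell$ stay bounded by (2). Mixed volumes are continuous and mixed area measures are weakly continuous, so we can pass to the limit along a subsequence.

*Proof.* We use induction on $n$. For $n=2$ we have $Q(f)=\int(f'^2-f^2)$, and (3) follows from Fourier series. Let $n\ge3$ and write $\mathcal A=(A_1,\mathcal A')$. The constants below depend only on $\mathcal A^0$.

**Step 1: an inscribed zonoid.** Let $E_J$ be the direction space of $\sum_{j\in J}A_j^0$, and let $k=\dim E_{\{1\}}\ge3$. The projection of $(A^0_2,\dots,A^0_{n-2})$ to $e^\perp$ is supercritical unless $e\in E_J$ for some nonempty $J\not\ni1$ with $\dim E_J=|J|+2$. No such $E_J$ contains $E_{\{1\}}$, because $\mathcal A^0$ is supercritical. Hence $E_{\{1\}}$ has a basis of unit vectors $e^0_1,\dots,e^0_k$ that give supercritical projections.

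Fix $\varrho>0$ such that $A_1^0$ contains a translate of $\operatorname{conv}(0,4k\varrho e_1^0,\dots,4k\varrho e^0_k)$. Choose small disjoint closed caps $U_a$ around the $e_a^0$. Every smooth $A_1$ close enough to $A_1^0$ contains a nearby simplex. Its interior therefore contains a translate of $\varrho\sum_aI_{e_a}$, for some $e_a\in\operatorname{int}U_a$.

Smooth the point masses at the $e_a$ and translate $A_1$. We obtain a measure $\pi\ge0$ with smooth density, carried by $\bigcup U_a$, such that $\pi(U_a)=\varrho$ and
$$Z:=\int I_e\,d\pi(e)\subset A_1 .$$
The function $h_Z$ is in $C^\infty(\mathbb S)$, being the cosine transform of a smooth function. If the caps are small, $Z$ is close to $\varrho\sum I_{e^0_a}$. So (2) gives
$$[Z,Z]\ge c,\qquad \int\ell^2d\mu_Z\ge c|\ell|^2.\tag{4}$$

A subscript $\mathcal Z$ will refer to the tuple $(Z,\mathcal A')$, and a subscript $e$ to $(I_e,\mathcal A')$. By the projection formula, the forms and measures of $(I_e,\mathcal A')$ are a fixed multiple of those of the smooth tuple $\mathcal A'|e^\perp$ in $e^\perp$, with functions restricted to $e^\perp$. By linearity,
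$$Q_{\mathcal Z}(f)=\int Q_e(f)\,d\pi(e),\qquad\|f\|_{\mathcal Z}^2=\int\|f\|_e^2\,d\pi(e).$$
We take the caps and the neighbourhood so small that the induction hypothesis and (2) hold uniformly for $\mathcal A'|e^\perp$, $e\in\bigcup U_a$. We also require that vectors from three different caps are uniformly linearly independent.

**Step 2: an eigenfunction.** Let $\lambda\ge0$ be the infimum of $Q(u)$ over $u\in H^1(\mathbb S)$ with $\int u^2d\mu_Z=1$ that are orthogonal in $L^2(\mu_Z)$ to constants and linear functions. We will show that $\lambda\ge c$, and we may assume $\lambda\le1$.

A minimizing sequence is bounded in $L^1$ by Lemma 3(c). For the fixed smooth tuple $\mathcal A$ we have $T>0$, so the sequence is bounded in $H^1$, by interpolating $L^2$ between $L^1$ and $H^1$. Thus a minimizer $u$ exists. It is smooth by elliptic regularity, and it satisfies
$$S(u,\mathcal A)=-(\lambda u+b+\ell_0)\,\mu_Z$$
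for a constant $b$ and a linear $\ell_0$. Testing with $\ell_0$ gives $\ell_0=0$. Testing with $h_Z$ gives $b[Z,Z]=-\lambda\int uh_Z\,d\mu_Z$. Therefore
$$S(u,\mathcal A)=-\gamma\,\mu_Z,\qquad\gamma=\lambda u+b,\qquad|b|\le C\lambda.\tag{5}$$

**Step 3: replacing $A_1$ by $Z$.** Let $q$ be the mixed discriminant form determined by $\mathcal A'$. Equation (5) says that $q(H_u+\gamma H_Z,H_{A_1})=0$. By (1), $q(H_u+\gamma H_Z,H_u+\gamma H_Z)\le0$, and so
$$q(H_u,H_u)\le-2\gamma\,q(H_u,H_Z).$$
Multiply by $w=h_{A_1}-h_Z\ge0$ and integrate. By the symmetry of mixed volumes,
$$Q_{\mathcal Z}(u)-Q(u)\le-2[w\gamma,u]_{\mathcal Z}.$$
Since $|w|+|\nabla w|\le C$, we have $\|w\gamma\|_{\mathcal Z}\le C\lambda(1+\|u\|_{\mathcal Z})$. Hence
$$Q_{\mathcal Z}(u)\le C\lambda\,(1+\|u\|^2_{\mathcal Z}).\tag{6}$$

**Step 4: gluing the projections.** For $e\in\bigcup U_a$ put
$$\beta(e)=Q_e(u)+2[u,A_1]_e^2/[A_1,A_1]_e\ \ge0.$$
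Here $[A_1,A_1]_e\ge c$ by (2), and $|[u,A_1]_e|=|[u,I_e]|\le C\lambda$ by (5). So (6) gives
$$\bar\beta:=\int\beta\,d\pi\le C\lambda\,(1+\|u\|^2_{\mathcal Z}).\tag{7}$$
By the induction hypothesis and Lemma 3(c), there is $\ell_e$ with $\|u-\ell_e\|_e^2\le C\beta(e)$. The same holds for every point of the line $\Gamma_e=\ell_e+\mathbb Re$.

Let $e,e'$ lie in different caps. Lemma 3(a), applied in $e^\perp$ and in $e'^\perp$, gives
$$\int(\ell_e-\ell_{e'})^2\,dS(I_e,I_{e'},\mathcal A')\le C(\beta(e)+\beta(e')).$$
This measure is carried by $\{e,e'\}^\perp$. By (2) in $e^\perp$, the left side is at least $c\operatorname{dist}(\ell_e-\ell_{e'},\operatorname{span}(e,e'))^2$. Thus
$$\operatorname{dist}(\Gamma_e,\Gamma_{e'})^2\le C(\beta(e)+\beta(e')).$$

Three lines with uniformly independent directions and pairwise distances at most $\tau$ pass within $C\tau$ of a common point. To see this, make them parallel to the first three axes by a linear map of bounded distortion. The $j$th coordinate is constant on each line not parallel to the $j$th axis, and these constants differ by at most $C\tau$. Take one of them as the $j$th coordinate of the point.

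Choose $v_a\in U_a$ for $a=1,2,3$ with $\beta(v_a)\le\bar\beta/\varrho$. Let $\ell$ be within $C\bar\beta^{1/2}$ of the three lines $\Gamma_{v_a}$. Given any $e\in\bigcup U_a$, apply the same fact to $\Gamma_e$ and two of these lines that come from other caps. Those two lines have uniformly independent directions, so they determine the common point up to the allowed error. We obtain $\operatorname{dist}(\ell,\Gamma_e)^2\le C(\beta(e)+\bar\beta)$, and hence $\|u-\ell\|^2_e\le C(\beta(e)+\bar\beta)$. Integration gives
$$\|u-\ell\|_{\mathcal Z}^2\le C\bar\beta.\tag{8}$$

Now $\mu_Z=S(A_1,Z,\mathcal A')$ is also the measure that the tuple $(Z,\mathcal A')$ assigns to the body $A_1$. Orthogonality, (4) and Lemma 3(a) therefore give
$$1+c|\ell|^2\le\int(u-\ell)^2d\mu_Z\le C\|u-\ell\|^2_{\mathcal Z}.$$
Together with (7) and (8), this yields
$$1+\|u\|_{\mathcal Z}^2\le C\|u-\ell\|^2_{\mathcal Z}\le C\lambda\,(1+\|u\|_{\mathcal Z}^2).$$
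So $\lambda\ge c$.

**Step 5: conclusion.** Given $f$, write $f=f_0+ah_Z$ with $[f_0,Z]=0$. Let $\ell_1$ be the $L^2(\mu_Z)$-projection of $f_0$ on the linear functions. Since $\lambda\ge c$,
$$\int(f-\ell_1)^2d\mu_Z\le CP_Z(f)\le CP_B(f).$$
The same argument for each $A_j$ gives $Z_j$ and $\ell_j$ with $\int(f-\ell_j)^2d\mu_{Z_j}\le CP_B(f)$. By Lemma 3(c), $(\int|f-\ell_j|\,d\mu_B)^2\le CP_B(f)$. Hence $|\ell_j-\ell_1|^2\le CP_B(f)$ by (2).

Summing over $j$ gives $\int(f-\ell_1)^2d\mu_D\le CP_B(f)$ for $D=\sum_jZ_j$. The spaces $E_{\{j\}}$ span $\mathbb R^n$, so $D\supset cB$ if the caps were chosen small enough. Lemma 3(b) now gives (3). ∎

## 4. Three estimates for area measures

Fix $n,i$ as in Theorem 1 and put $m=n-i$. Let $M\in\mathcal K(r,R)$ be smooth. In this section the forms belong to the tuple $(M[i-1],B[n-1-i])$. Thus $\mu_B=S_{i-1}(M)$, and we write $\nu=\mu_M=S_i(M)$. All constants are independent of $M$.

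**Lemma 5.** *There is $\theta\in(0,1]$ such that $\int_Uf^2d\nu\le C\,\nu(U)^\theta\|f\|^2$ for all Borel sets $U$ and Lipschitz functions $f$.*

*Proof.* We may assume that $f$ is smooth and $rB\subset M\subset2RB$. We show the order $i$ as a subscript. We prove by induction on $i\ge1$, with no exclusion of $(3,1)$, that for some $\theta_i>0$,
$$\int(|f|-s)_+^2\,dS_i(M)\le Cs^{-\theta_i}\qquad(\|f\|_i\le1,\ s>0).\tag{9}$$
The lemma follows by using $f^2\le2s^2+2(|f|-s)_+^2$ and optimizing in $s$.

Lemma 3(a) gives (9) for bounded $s$. It also gives, for every $g$,
$$\int(|g|-s)_+^2\,dS_i(M)\le C\|g\|_i\Big(\int(|g|-s)_+^2\,dS_{i-1}(M)\Big)^{1/2}.\tag{10}$$
For $i=1$, (9) follows from (10) and the Sobolev inequality on $\mathbb S$.

Let $i\ge2$ and $\Lambda\ge\max\{1,8/r\}$. By Lemma 3(a,b),
$$Q_i(g)+\Lambda\int(g-f)^2d\nu\ \ge\ c\|g\|_i^2+\frac\Lambda2\int(g-f)^2d\nu-C.$$
So the left side has a minimizer $g$. It is smooth and satisfies $S(g,M[i-1],B[n-1-i])=\Lambda(g-f)\nu$. Comparison with $f$ gives $\|g\|_i\le C$ and $\int(g-f)^2d\nu\le C/\Lambda$. By (1),
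$$S(g,g,M[i-2],B[n-1-i])\le\Lambda^2(g-f)^2\nu.$$
Integrating against $h_M-r\ge0$ gives $rQ_{i-1}(g)-Q_i(g)\le C\Lambda$. Since $\int g^2dS_{i-1}(M)\le C$, Lemma 3(b) yields $\|g\|_{i-1}^2\le C\Lambda$.

The induction hypothesis for $g$, together with (10), now gives
$$\int(|f|-s)_+^2d\nu\le C\Lambda^{-1}+C\big(\Lambda^{1+\theta_{i-1}/2}s^{-\theta_{i-1}}\big)^{1/2}.$$
For large $s$, take $\Lambda$ to be a small power of $s$. ∎

**Lemma 6.** *Suppose that $\gamma=1$, or that $0<\gamma\le2$ and $\gamma<m$. Then for all $z\in\mathbb S$ and $\rho>0$,*
$$\int_{|x-z|\le\rho}f^2d\mu_B\le C_\gamma\,\rho^\gamma\|f\|^2 .$$

*Proof.* Let $\sigma_{i-1}$ be the elementary symmetric function of order $i-1$ of the eigenvalues of $H_M$. Up to a common factor, the eigenvalues of $T$ are obtained from $\sigma_{i-1}$ by omitting one variable. Each is at most $\sigma_{i-1}$, and their sum is $m\sigma_{i-1}$. Hence $T\le\frac1m(\operatorname{tr}T)\,\mathrm{Id}$.

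Put $\xi=1-\langle x,z\rangle=|x-z|^2/2$ and $\psi=(\xi+\rho^2)^{-\gamma/2}$. Since $\nabla^2\xi=(1-\xi)\mathrm{Id}$ and $|\nabla\xi|^2\le2\xi$,
$$\operatorname{div}(\psi T\nabla\xi)\ge\psi\Big(1-\xi-\frac\gamma m\,\frac{\xi}{\xi+\rho^2}\Big)\operatorname{tr}T.$$
Multiply by $f^2$, integrate by parts and use $\psi\xi\le2$. This gives
$$\int f^2\psi\Big(1-\frac\gamma m\,\frac\xi{\xi+\rho^2}\Big)d\mu_B\le 2\|f\|^2+C\|f\|\Big(\int f^2\psi^2\xi\,d\mu_B\Big)^{1/2}.$$
If $\gamma=1$, then $\psi^2\xi\le1$. The weight on the left is then nonnegative, and at least $c/\rho$ where $|x-z|\le\rho$. If $\gamma<m$, use $\psi^2\xi\le2\psi$ and absorb the last term to get $\int f^2\psi\,d\mu_B\le C\|f\|^2$. In both cases the claim follows. ∎

The next lemma is the source of the exponent $p$. We write $\bar\nabla h_L(x)$ for the point of a smooth body $L$ with outer normal $x$.

**Lemma 7.** *Let $L$ be smooth, with $rB\subset L\subset R'B$ and $H_L\le2H_M$. Let $a\in R'B$ and $\phi=\langle a,\cdot\rangle-h_L$. Suppose that $\phi\le\Delta$ on $\mathbb S$ and $\phi(x_0)\ge\eta>0$ for some $x_0\in\mathbb S$. Put $b=\bar\nabla h_L(x_0)$. Then every Lipschitz $f\ge\phi$ satisfies*
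$$\|f\|^2\ge c\,\eta^{p+1}.\tag{11}$$
*If $2i\ge n$, then also, for each $\kappa\in(0,1)$,*
$$\|f\|^2\ge c_\kappa\,\eta^{i+1+\kappa}\,|a-b|/\Delta.\tag{12}$$

*Proof.* The function $\phi_b=\langle b,\cdot\rangle-h_L$ is nonpositive and vanishes at $x_0$. Put
$$a'=\frac{a+b}2,\qquad g=h_L-\Big(1-\frac{\eta}{4R'}\Big)\langle a',\cdot\rangle,\qquad N=\{x\in\mathbb S:g(x)<0\}.$$
Then $g(x_0)\le-\eta/4$. On $N$ we have $\langle a',x\rangle>r$, and hence $\phi+\phi_b\ge c\eta$. Consequently
$$f\ge c\eta\quad\text{and}\quad0\le\langle a-b,x\rangle=\phi-\phi_b\le2\Delta\qquad\text{on }N.\tag{13}$$

Project $N$ centrally to the hyperplane tangent to $\mathbb S$ at $a'/|a'|$. This map has bounded distortion on $\{\langle a',x\rangle>r\}$. On the hyperplane, the 1-homogeneous function $g$ is convex and uniformly Lipschitz, with minimum at most $-\eta/4$. The image of $N$ is the convex set $\Omega=\{g<0\}$. It is uniformly bounded and contains a ball of radius $c\eta$.

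Use the centre and axes of the John ellipsoid $E$ of $\Omega$ as coordinates. Then $E\subset\Omega\subset nE$, and the semiaxes satisfy
$$c\eta\le\lambda_1\le\dots\le\lambda_{n-1}\le C.$$
Each point of $\frac12E$ is a convex combination of a point of $E$ and a minimum point of $g$, the latter with weight $1/(2n+2)$. So $g\le-c\eta$ on $\frac12E$.

Put $\rho=\lambda_i$ and write $y=(y',y'')\in\mathbb R^{i-1}\times\mathbb R^m$. Fix $y''$ with $|y''|\le\rho/2$. Then $g(0,y'')\le-c\eta$, and $g$ vanishes on the boundary of the slice $\Omega_{y''}$, which lies in $\prod_{j<i}[-n\lambda_j,n\lambda_j]$. If $|\zeta_j|\le c'\eta/\lambda_j$ for all $j<i$, then $g-\langle\zeta,y'\rangle$ has an interior minimum on the slice. So the gradient image of the slice contains all these $\zeta$, and
$$\int_{\Omega_{y''}}\det\nabla^2_{y'}g\;dy'\ge\frac{c\,\eta^{i-1}}{\lambda_1\cdots\lambda_{i-1}}.$$
For $i=1$, the integral and the empty product are read as 1.

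The Hessian of $g$ is congruent to $H_L$ through maps that are uniformly bounded and have uniformly bounded inverses. As $H_L\le2H_M$, the density of $\mu_B=S_{i-1}(M)$ in these coordinates is at least $c\det\nabla^2_{y'}g$. All the slices considered lie in a ball of radius $C\rho$. Integrate in $y''$, and use (13) and Lemma 6, to obtain
$$\|f\|^2\ge\frac{c\,\eta^{i+1}\rho^{m-\gamma}}{\lambda_1\cdots\lambda_{i-1}}.\tag{14}$$

For (11), bound the denominator by $\rho^{i-1}$. If $m\ge3$, take $\gamma=2$. Since $c\eta\le\rho\le C$, we get
$$\|f\|^2\ge c\,\eta^{i+1}\rho^{n-1-2i}\ge c\,\eta^{p+1}.$$
If $m\le2$, then $p=i\ge2$. Taking $\gamma=1$ gives $\|f\|^2\ge c\eta^{i+1}\rho^{m-i}\ge c\eta^{i+1}$.

For (12), we have $i\ge2$ and $m\le i$. By (13), the function $\langle a-b,\cdot\rangle$ is $O(\Delta)$ on $E$, so $|a-b|\le C\Delta/\lambda_1$. Bound the denominator in (14) by $\lambda_1\rho^{i-2}$. Take $\gamma=1$, $2-\kappa$ or $2$ according as $m=1$, $m=2$ or $m\ge3$. In each case the exponent $m-\gamma-i+2$ of $\rho$ is at most $\kappa$, and (12) follows. ∎

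## 5. The estimates in Theorem 1

By approximation we may assume that $K$ and $L$ are smooth; in (c), we rescale one approximant to keep the hypothesis. Put
$$u=h_K-h_L,\qquad\sigma=S_i(K)-S_i(L),\qquad\varepsilon=d_{bL}(S_i(K),S_i(L)).$$
Let $M_t=(1-t)L+tK$. A subscript $t$ refers to the tuple $\mathcal A_t=(M_t[i-1],B[n-1-i])$. We use the notation of Section 4 with $M=M_{1/2}$.

By the monotonicity of mixed discriminants, $\|\cdot\|_t\ge c\|\cdot\|$ for $t\in[\frac14,\frac34]$. For the same reason, $S_i(K)$, $S_i(L)$ and all the measures $S(L,\mathcal A_t)$ are at most $2^i\nu$.

### 5.1 The energy estimate

The function $\varphi(t)=[M_t,M_t]_t^{1/(i+1)}$ is a constant multiple of $V_{i+1}(M_t)^{1/(i+1)}$. It is concave by the general Brunn–Minkowski theorem, and $c\le\varphi\le C$, $|\varphi'|\le C$. Differentiation gives
$$[u,M_t]_t=\varphi^i\varphi',\qquad Q_t(u)+\frac{2[u,M_t]_t^2}{[M_t,M_t]_t}=\varphi^{i-1}\varphi'^2-\tfrac1i\varphi^i\varphi''.$$
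Up to translations, the tuples $\mathcal A_t$ lie in a fixed compact supercritical family. Apply Proposition 4 and Lemma 3(c), and integrate over $t\in[\frac14,\frac34]$. This gives
$$\min_\ell\|u-\ell\|^2\le C\max_{[1/4,\,3/4]}|\varphi'|.\tag{15}$$

Next we show that $|\varphi'|\le C\varepsilon$. Put $\varphi_0=\varphi(0)$ and $\varphi_1=\varphi(1)$. Let both bodies contain the origin, and test $\sigma$ with $h_K$ and $h_L$. We get
$$\varphi_0^i(\varphi_0+\varphi'(0))\le\varphi_1^{i+1}+C\varepsilon,\qquad\varphi_1^i(\varphi_1-\varphi'(1))\le\varphi_0^{i+1}+C\varepsilon.$$
By concavity, the two parentheses are at least $\varphi_1$ and $\varphi_0$ respectively. Hence $|\varphi_1-\varphi_0|\le C\varepsilon$. The same inequalities then give $\varphi'(0)\le C\varepsilon$ and $\varphi'(1)\ge-C\varepsilon$, as required.

Translate $K$ so that the minimum in (15) is attained at $\ell=0$. This translation is bounded, because $\|\ell\|\ge c|\ell|$. Put $\delta=\max|u|$, so that $\delta(K,L)\le\delta\le C$. We may assume $\delta>0$. Exchanging $K$ and $L$ if necessary, we may also assume $\delta=\max u$. Choose the origin so that $rB\subset L$ and $K,L\subset R'B$, where $R'=R'(n,r,R)$.

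Apply (11) with $f=u$, with $x_0$ a maximum point of $u$, and with $a=\bar\nabla h_K(x_0)$. We obtain
$$c\,\delta^{p+1}\le\|u\|^2\le C\max_{[1/4,\,3/4]}|\varphi'|\le C\varepsilon.\tag{16}$$
If $2i<n$, then $p+1=n-i$, which proves that case of (b). If $\varphi_0=\varphi_1$, concavity bounds the maximum in (16) by $8(\varphi(\frac12)-\varphi_0)$, which proves (c).

### 5.2 Level sets

The remaining assertions gain a further power of $\delta$ by truncation. Let $s_*=\max u/h_L$, which is comparable to $\delta$. For $0\le s<s_*$ put
$$f_s=(u-sh_L)_+,\qquad U_s=\{f_s>0\},\qquad\omega(s)=\nu(U_s),\qquad X(s)=\|f_s\|^2 .$$
We have $\sigma=i\int_0^1S(u,\mathcal A_t)\,dt$ and $[f_s,u]_t=-Q_t(f_s)+s[f_s,L]_t$. Apply Lemma 3(b) to each $\mathcal A_t$ with $D=L$, and integrate over $t\in[0,1]$. Since $0\le f_s\le\delta$, this gives
$$X(s)\le C\Big|\int f_s\,d\sigma\Big|+C\delta^2\omega(s).\tag{17}$$

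Let $\tau>0$ and $s+\tau<s_*$. On $U_{s+\tau}$ we have $f_s\ge r\tau$. Lemma 5, Lemma 3(a) and (16) therefore give
$$\tau^2\omega(s+\tau)\le C\,\omega(s+\tau)^\theta X(s),\qquad s^2\omega(s)\le C\varepsilon.\tag{18}$$

For any $x_0\in U_{s+\tau}$, Lemma 7 applies to $f_s$ with $a=\bar\nabla h_K(x_0)/(1+s)$, $\eta=c\tau$ and $\Delta=\delta$. Hence
$$X(s)\ge c\,\tau^{p+1}.\tag{19}$$

### 5.3 Proof of (a)

Let $\varepsilon_1=d_{LP}(S_i(K),S_i(L))$. Let $f\ge0$ have Lipschitz constant at most $A$, and let $\mu,\mu'$ be the two area measures in either order. Then $\mu(f>t+A\varepsilon_1)\le\mu'(f>t)+\varepsilon_1$. Integrating over $0\le t\le\max f$ gives
$$\Big|\int f\,d\sigma\Big|\le\varepsilon_1\max f+CA\,\varepsilon_1\,\nu(f>0).\tag{20}$$
In particular $\varepsilon\le C\varepsilon_1$.

Suppose that $\varepsilon_1\le\zeta\delta^p$ for a small constant $\zeta$. As $p\ge2$, we have $\varepsilon_1\le C\zeta\delta^2$. So (17) and (20) give
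$$X(s)\le C\zeta\delta^{p+1}+C\delta^2\omega(s).$$
For $s\le s_*/2$, (19) gives $X(s)\ge c\delta^{p+1}$. If $\zeta$ is small, we can absorb the first term on the right, and
$$c\,\delta^{p+1}\le X(s)\le C\delta^2\omega(s)\qquad(0\le s\le s_*/2).\tag{21}$$

Put $s_k=s_*(\frac12-2^{-k-2})$ and $\omega_k=\omega(s_k)$. By (18) and (21),
$$\omega_{k+1}\le C\,4^k\omega_k^{1+\theta},\qquad\omega_0\le C\zeta.$$
For small $\zeta$, induction gives $\omega_k\le4^{-k/\theta}\omega_0\to0$. This contradicts (21). Hence $\varepsilon_1>\zeta\delta^p$, which is (a).

### 5.4 Proof of (b) for $2i\ge n$

Here $p=i\ge2$. Fix $\kappa\in(0,1)$ and an integer $N\ge(i+2)/(\kappa\theta)$. Constants may now depend on $\kappa$ and $N$. We show that $\delta^{i+2\kappa}\le C\varepsilon$. By (16), it suffices to show that $\varepsilon\le\delta^{i+2\kappa}$ and $\delta\le1$ together force $\delta\ge c$.

Put $\tau=s_*/(N+2)$ and
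$$G(s)=\delta+\sup_{U_s}|\bar\nabla h_K-\bar\nabla h_L|.$$
Both the maximum and the Lipschitz constant of $f_s$ are at most $CG(s)$. So $|\int f_s\,d\sigma|\le C\varepsilon G(s)$.

Let $s\in\{\tau,2\tau,\dots,N\tau\}$ and $x_0\in U_s$. Apply (12) to $f_{s-\tau}$, with the choices made for (19). The points $a,b$ satisfy
$$|a-b|\ge\phi(x_0)\ge c\delta,\qquad|a-b|\ge|\bar\nabla h_K(x_0)-\bar\nabla h_L(x_0)|-C\delta.$$
Taking the supremum over $x_0$ gives $X(s-\tau)\ge c\,\delta^{i+\kappa}G(s)$.

By (18), we also have $\omega(s)\le C\delta^{2\kappa}$, and hence $\delta^2\omega(s)\le C\delta^{2\kappa\theta}X(s-\tau)$. Inserting these bounds in (17) gives
$$X(s)\le C\delta^{\kappa\theta}X(s-\tau).$$
After $N$ steps, using (19) and $X(0)\le C$, we obtain
$$c\,\delta^{i+1}\le X(N\tau)\le C\delta^{i+2}.$$
Thus $\delta\ge c$. As $\kappa$ is arbitrary, (b) follows.

## 6. Optimality

For a polytope $P$, the measure $S_i(P)$ is a constant multiple of $\sum_FV_i(F)\,\mathcal H^{n-1-i}|_{N(P,F)\cap\mathbb S}$. The sum runs over the $i$-faces $F$, and $N(P,F)$ is the normal cone [S14, §4.2]. In both examples below, $t$ is small, $L\subset K$, and a comparison of widths gives $\delta(K,L)\ge ct$.

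*Cutting off a vertex.* Let $K=[0,1]^n$ and $L=K\cap\{\sum x_j\ge t\}$. Each $i$-face of $K$ keeps its normal cone and loses volume $O(t^i)$. Each new $i$-face has volume $O(t^i)$. So $\|\sigma\|_{TV}=O(t^i)$, and the same bound holds for $d_{bL}$. Likewise $V_{i+1}(K)-V_{i+1}(L)=O(t^{i+1})$.

*Raising a facet.* Let $L=[-1,1]^n$ and $K=\operatorname{conv}(L\cup\{(1+t)e_n\})$. Then $0\le u\le t$, and $u$ vanishes outside a cap of radius $O(t)$ about $e_n$. So $\sigma$ is carried by that closed cap. Each $S_i(M_s)$, $0\le s\le1$, gives the cap mass $O(t^{n-1-i})$. Hence $\|\sigma\|_{TV}=O(t^{n-1-i})$ and
$$V_{i+1}(K)-V_{i+1}(L)=c\int_0^1\!\!\int u\,dS_i(M_s)\,ds=O(t^{n-i}).$$
If $f$ is 1-Lipschitz and $|f|\le1$, then $f(x)-f(e_n)x_n=O(t)$ on the cap. Since $\sigma$ annihilates linear functions, $d_{bL}(S_i(K),S_i(L))=O(t^{n-i})$.

As $d_{LP}\le\|\sigma\|_{TV}$, these examples prove the optimality claims in (a) and (b). For (c), take the example with $V_{i+1}(K)-V_{i+1}(L)=O(t^{p+1})$. Dilate $L$ by a factor $1+O(t^{p+1})$ to make the two intrinsic volumes equal. Then $\delta(K,L)\ge ct$ still holds, while the left side of (c) is $O(t^{p+1})$. This completes the proof of Theorem 1. ∎
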